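# Deletion codes with redundancy below (7/4) t log n

Claude

*Autonomous unpublished manuscript*

## Abstract

Levenshtein showed in 1965 that the least redundancy of a length-$n$ code correcting $t$ deletions lies between about $t\log n$ and $2t\log n$. En Gad recently lowered the upper coefficient to $2t-1$ and left open whether this is optimal. We show that it is not optimal for any $t\ge2$, even when substitutions are allowed. For deletions the coefficient is below $7t/4$, so the factor 2 is not even asymptotically correct as $t$ grows. For two and three deletions we obtain the coefficients $11/4$ and $4$. The method adapts the idea behind McCauley's locality-sensitive hash for edit distance: hash a string by editing it at random.

## 1. Introduction

Let $\Sigma$ be an alphabet of size $q\ge2$. Write $d(x,y)$ for the least number of insertions and deletions that turn $x$ into $y$. Write $\mathrm{ED}(x,y)$ for the distance when substitutions are also allowed.

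A code $C\subseteq\Sigma^n$ corrects $t$ deletions exactly when $d(x,y)>2t$ for all distinct codewords. It corrects $t$ edits exactly when $\mathrm{ED}(x,y)>2t$ for all distinct codewords. Its redundancy is $n\log q-\log|C|$, with logarithms to base 2. Let $r_{\rm del}(n,t)\le r_{\rm edit}(n,t)$ be the least possible redundancies.

### Previous results

Fix $q$ and $t\ge2$.

- Levenshtein's packing and greedy arguments [1] give $t\log n-O(1)\le r_{\rm del}(n,t)\le2t\log n+O(1)$.
- Alon, Bourla, Graham, He and Kravitz [2] lowered the upper bound by $\log\log n$.
- En Gad [3] proved $r_{\rm edit}(n,t)\le(2t-1)\log n+O(\log\log n)$. This is the best previous bound for deletions as well. He writes: "Whether our coefficient $2t-1$ is optimal for deletion or edit correction remains open, even in the binary case."
- Explicit codes have recently reached the coefficient $2t$ [4, 5, 6].

### New results

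**Theorem 1.** For all $q,t,n\ge2$,
$$r_{\rm del}(n,t)\le c_t\log n+O\big(t\log(qt\log n)\big),\qquad c_t=2t-\frac{\lfloor(t+1)^2/4\rfloor}{t+1}<\frac{7t}{4}.$$
The implied constant is absolute.

**Theorem 2.** Fix $q,t\ge2$. Let $m$ be the least prime greater than $(2t-2)!$, and put $\varepsilon_t=1/((t-1)m+1)$. Then
$$r_{\rm edit}(n,t)\le(2t-1-\varepsilon_t)\log n+O(\log\log n).$$
In particular, $r_{\rm edit}(n,2)\le\frac{11}{4}\log n+O(\log\log n)$.

**Theorem 3.** For fixed $q$, we have $r_{\rm del}(n,3)\le4\log n+O(\sqrt{\log n\log\log n})$.

For deletion codes, the coefficients of $\log n$ compare as follows.

| $t$ | 2 | 3 | 4 | 5 | 11 | 99 |
|---|---|---|---|---|---|---|
| Previous best [3] | 3 | 5 | 7 | 9 | 21 | 197 |
| This paper | 2.75 | 4 | 6.8 | 8.5 | 19 | 173 |

These theorems answer En Gad's question in the negative for every $t\ge2$. They are existence results, and they do not reach the lower bound $t\log n$.

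### The idea

McCauley's hash [7], which builds on the embedding of Chakraborty, Goldenberg and Koucký [8], edits its input at random. It guesses any prescribed sequence of $r$ edits with probability about $p^r$, and the rate $p$ is tuned to be polynomially small.

We use the same mechanism to separate close strings. We edit $x$ at rate $\lambda=n^{-\gamma}$ to obtain a string $z$, and we output $z$ with a BCH syndrome of the edits. The syndrome has about $n^t$ values and ensures that confusable strings never share an output.

The hash of $x$ guesses the edits leading to a confusable string with probability about $\lambda^{2t}$. So the roughly $n^{2t}$ strings confusable with $x$ have heavily overlapping output distributions, and excluding them all costs much less than a union bound suggests. The guess fails when edits fall close together. Such a failure matters only if it occurs for both strings of a confusable pair.

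The only coding results we quote are the binary BCH bound and a theorem of Yekhanin and Dumer. Both are stated where they are used.

### Repeat-free strings

Put $w=\lceil3\log n\rceil$. Call $x\in\Sigma^n$ *repeat-free* if its length-$w$ substrings are all distinct. Two distinct windows of a uniformly random string agree with probability $q^{-w}$, even if they overlap. So at least a $1-1/n$ fraction of strings are repeat-free. This restriction is standard and is also used in [3].

## 2. From randomized hashes to codes

We select codewords with shared random thresholds, as in correlated sampling [9], and then expurgate.

**Lemma 4.** Let $G$ be a graph on a finite set $X$. For each $x\in X$, let $K(\cdot\mid x)$ be a nonnegative function on a finite set of outputs, with total mass in $[1/2,1]$. Suppose that adjacent vertices have disjoint supports.

For each ordered adjacent pair $(x,y)$, split
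$$K(\cdot\mid y)=K^{\rm good}_x(\cdot\mid y)+K^{\rm bad}_x(\cdot\mid y)$$
into nonnegative parts, and let $\beta(x,y)$ be the mass of the bad part. Suppose that for every $x$,
$$\sum_o\max_{y\sim x}K^{\rm good}_x(o\mid y)\le A,\qquad\sum_{y\sim x}\beta(x,y)\beta(y,x)\le B.$$
Then $G$ has an independent set of size at least $|X|/(256(1+A+B))$.

*Proof.* Put $\rho=1/(32(1+A+B))$. Give each output $o$ an independent uniform number $U_o\in[0,1]$. Say that $y$ *accepts* $o$ if $U_o<\rho K(o\mid y)$. Call an output $o$ of $y$ *$x$-good* if $K^{\rm good}_x(o\mid y)\ge K(o\mid y)/2$, and *$x$-bad* otherwise.

Keep $x$ if it accepts some output and neither of these events occurs:

1. Some neighbour $y$ accepts an $x$-good output.
2. For some neighbour $y$, the vertex $y$ accepts an $x$-bad output and $x$ accepts a $y$-bad output.

Suppose adjacent vertices $x,y$ are both kept. Event 1 occurs for neither, so each accepts an output that is bad for the other. This is event 2, a contradiction. The kept vertices therefore form an independent set.

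The probability that $x$ accepts some output is at most $\rho$ and at least $1-e^{-\rho/2}\ge\rho/4$. Event 1 requires $U_o<2\rho\max_{y\sim x}K_x^{\rm good}(o\mid y)$ for some $o$, so it has probability at most $2\rho A$. By disjointness of supports, it is independent of what $x$ accepts.

A neighbour $y$ accepts an $x$-bad output with probability at most $2\rho\beta(x,y)$. By the same independence, event 2 has probability at most $4\rho^2B$. Hence $x$ is kept with probability at least $\rho/4-\rho^2(2A+4B)\ge\rho/8$. Taking the expected number of kept vertices finishes the proof. ∎

## 3. Proof of Theorem 1

In this section $f\lesssim g$ means $f\le(qt\log n)^{O(t)}g$. Set
$$j=\lfloor t/2\rfloor,\qquad\gamma=\frac{t-j}{2(t+1)},\qquad\lambda=n^{-\gamma},\qquad L=12tw.$$
Then $\lambda\le1$ and $n\lambda^2\ge1$. Let $X$ be the set of repeat-free strings of length $n$, and join distinct $x,y\in X$ when $d(x,y)\le2t$.

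### 3.1 The hash

A string of length $k$ has *sites* $0,\dots,k$, namely its gaps, including the two ends. An *operation* at a site either inserts a symbol there or deletes the next symbol. A *script* is a set of operations whose sites are pairwise at least $L$ apart.

Write $S(y)$ for the result of applying the script $S$ to $y$, and define
$$M(y,z)=\sum_{S:\,S(y)=z}\lambda^{|S|},\qquad Z_{|y|}=\sum_zM(y,z).$$
The second sum depends only on $|y|$. Increasing the length by one creates $q+1$ new operations, and a script contains at most one of them. Hence
$$Z_k\le Z_{k+1}\le(q+2)Z_k.\tag{1}$$

To hash $y\in X$, choose a script $S$ with probability $\lambda^{|S|}/Z_n$. Subsets of scripts are scripts, so every fixed set $R$ of operations satisfies
$$\Pr[R\subseteq S]\le\lambda^{|R|}.\tag{2}$$
Put $z=S(y)$ and
$$\Phi(y,S)=\{(S\setminus\{e\})(y):e\in S\}.$$
Each member of $\Phi(y,S)$ is obtained from $z$ by undoing one operation.

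Choose a field $\mathbb F$ of characteristic 2 and size $O(qn)$. For each possible $z$, fix an injection $\iota_z$ from $\{v:d(v,z)=1\}$ into $\mathbb F\setminus\{0\}$. The hash outputs
$$\Big(z,\ \Big(\sum_{v\in\Phi(y,S)}\iota_z(v)^{2i-1}\Big)_{i=1}^t\Big).$$
Let $K(\cdot\mid y)$ be the distribution of this output.

We use the binary BCH bound [10]: two subsets of $\mathbb F\setminus\{0\}$ whose symmetric difference has size between 1 and $2t$ differ in one of the power sums of degrees $1,3,\dots,2t-1$.

### 3.2 Adjacent strings have disjoint supports

**Lemma 5.** If $x\sim y$ and $S(x)=S'(y)=z$, then
$$1\le|\Phi(x,S)\,\triangle\,\Phi(y,S')|\le2t.$$

*Proof.* Inverting $S$ and $S'$ gives sets $R,R'$ of operations on $z$ that produce $x$ and $y$. Within each set, the sites are at least $L-1$ apart.

Pair an operation of $R$ with one of $R'$ if their sites differ by at most $L/3$. Each operation has at most one partner. The operations thus form singletons and pairs, which we call *groups*. Groups do not interleave, and consecutive groups are separated by at least $L/3\ge(2t+1)w$ untouched symbols. We can therefore write
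$$x=u_0a_1u_1\cdots a_ku_k,\qquad y=u_0b_1u_1\cdots b_ku_k,$$
where $a_i,b_i$ come from the part of $z$ containing group $i$, and $|u_i|\ge(2t+1)w$ for $0<i<k$.

Take an optimal alignment of $x$ and $y$. It has at most $2t$ edits, so each inner $u_i$ of $x$ contains $w$ consecutive symbols matched to consecutive symbols of $y$. Since $y$ is repeat-free, they are matched to their own copy in the corresponding $u_i$ of $y$. Cut the alignment at these places. Removing a common prefix or suffix does not change $d$, so
$$\sum_id(a_i,b_i)\le d(x,y)\le2t.\tag{3}$$

Two operations from different groups, each applied alone to $z$, give different strings. Otherwise both would be insertions or both deletions, and the part of $z$ between them would equal its own shift by one position. That part would be constant. But it contains an inner $u_i$, which has length greater than $w$ and occurs in the repeat-free string $y$.

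So the groups contribute separately to the symmetric difference:

- A singleton contributes 1, and $d(a_i,b_i)=1$.
- A pair with $a_i=b_i$ contributes 0.
- A pair with $a_i\ne b_i$ contributes 2. Here $|a_i|\equiv|b_i|\pmod2$, so $d(a_i,b_i)\ge2$.

The total is at most $2t$ by (3). It is positive because $x\ne y$. ∎

Lemma 5 and the BCH bound give the disjointness required by Lemma 4. The parity step is the reason Theorem 1 does not cover substitutions.

### 3.3 Good and bad scripts

For each unordered adjacent pair $\{x,y\}$, fix an optimal alignment. Put consecutive edits in the same *block* when fewer than $4L$ matched symbols separate them. This gives a new decomposition
$$x=u_0a_1u_1\cdots a_hu_h,\qquad y=u_0b_1u_1\cdots b_hu_h,$$
in which every inner $u_i$ has length at least $4L$. If block $i$ has $k_i$ edits, then $\sum k_i\le2t$ and $|a_i|,|b_i|\le4Lk_i$. Call the block *simple* if $k_i=1$ and *compound* otherwise.

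The *zone* of block $i$ in $y$ consists of the sites of $b_i$ and the next $L+1$ sites on each side, where these exist. Zones are disjoint, and zone $i$ has at most $7Lk_i$ sites.

Given a script $S$ on $y$, call a block *crowded* if it is compound or its zone contains a site of $S$. Call $S$ *good for $x$* if at most $j$ blocks are crowded. Let $K_x^{\rm good}(\cdot\mid y)$ be the contribution of the good scripts to $K(\cdot\mid y)$, and let $K_x^{\rm bad}(\cdot\mid y)$ be the rest.

For $0\le c\le2t$, let $V_c(x)$ be the set of strings obtained by choosing $c$ disjoint substrings of $x$, each of length at most $15tL$, and making at most $16t$ insertions and deletions in them in total. Counting these choices gives
$$|V_c(x)|\lesssim n^c.\tag{4}$$

### 3.4 The bound on B

Suppose the pair $\{x,y\}$ has $s$ compound blocks. It then has at most $2t-s$ blocks. By (4), a fixed $x$ has $\lesssim n^{2t-s}$ such neighbours $y$.

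A bad script meets the zones of at least $j+1-s$ simple blocks. These zones contain $O(qtL)$ possible operations, so (2) gives $\beta(x,y)\lesssim\lambda^{j+1-s}$. This bound is trivial if $s\ge j+1$. The same bound holds for $\beta(y,x)$. Since $n\lambda^2\ge1$, we may take
$$B\lesssim\sum_{s=0}^tn^{2t-s}\lambda^{2(j+1-s)}\lesssim n^{2t}\lambda^{2(j+1)}.\tag{5}$$

### 3.5 The bound on A

Here we use the fact that a script can guess the uncrowded edits between $x$ and $y$.

Fix $y\sim x$ and a script $S$ on $y$ that is good for $x$. Suppose there are $c\le j$ crowded blocks and $f$ uncrowded blocks. Let $S_0$ consist of the operations of $S$ whose sites lie in zones. Then $|S_0|\le14t$, and for fixed $x,y$ there are $\lesssim1$ possibilities for $S_0$.

Form a string $v$ from $y$ by applying $S_0$ and changing $b_i$ back to $a_i$ in every uncrowded block. The string $v$ is determined by $x,y,S_0$. It differs from $x$ only around the $c$ crowded blocks, by at most $16t$ operations, so $v\in V_c(x)$.

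Let $T$ be the set of operations on $v$ consisting of $S\setminus S_0$ and the $f$ single operations $a_i\to b_i$. Then $T(v)=S(y)$. The set $T$ is a script, for the following reasons.

- Each of the $f$ added operations is the only operation in its zone, so it is at least $L$ from all the others.
- Two operations of $S\setminus S_0$ with no zone between them keep their distance.
- A zone lying between two operations of $S\setminus S_0$ spans at least $2L+2$ symbols of $y$, and at least $L$ of these survive in $v$.

For fixed $x,y,S_0$, the map $S\mapsto T$ is injective, and $|S|=|T|+|S_0|-f$.

Each crowded block accounts for at least two items among the edits of the alignment and the operations of $S_0$. Hence $f+2c\le2t+|S_0|$, which gives
$$\lambda^{|S|}\le\lambda^{2c-2t}\lambda^{|T|}.$$
Summing over $S_0$ and $T$, we obtain, for every string $z$ and every syndrome $\sigma$,
$$K^{\rm good}_x((z,\sigma)\mid y)\lesssim\frac1{Z_n}\sum_{c=0}^j\lambda^{2c-2t}\sum_{v\in V_c(x)}M(v,z).$$

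The right side does not depend on $y$, so it also bounds the maximum over $y\sim x$. Sum it over $z$ and over the $|\mathbb F|^t\lesssim n^t$ syndromes. By (1), $\sum_zM(v,z)=Z_{|v|}\lesssim Z_n$. With (4), this shows that we may take
$$A\lesssim n^t\sum_{c=0}^j\lambda^{2c-2t}n^c\lesssim n^{t+j}\lambda^{-2(t-j)}.\tag{6}$$

Our choice of $\gamma$ makes the exponents of $n$ in (5) and (6) both equal to
$$2t-\frac{(t-j)(j+1)}{t+1}=c_t.$$
Since $|X|\ge q^n/2$, Lemma 4 proves Theorem 1. ∎

## 4. A noisy copy supplies common coordinates

From now on $q$ and $t$ are fixed, $n$ is large, and "polylog" means $(\log n)^{O(1)}$. We again edit at random, now at a higher rate and without a separation rule. The noisy copy lets us replace edits by short bursts of substitutions.

### 4.1 The channel

Put $W=w^3$ and $\eta=1/W$. Delete each symbol of $x$ independently with probability $\eta$. Independently at each site, insert $k\ge0$ uniformly random symbols, where $k$ has probability
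$$\pi(k)\propto\eta^k/(k+1)^2.$$
Let $P(z\mid x)$ be the probability that the result is $z$. The next inequality has the form used to define pure differential privacy [11].

**Lemma 6.** If $\mathrm{ED}(x,y)\le2t$, then $P(z\mid y)\le\mathrm{polylog}\cdot P(z\mid x)$ for every $z$.

*Proof.* Since $d(x,y)\le4t$, it suffices to compare, in both directions, two strings that differ by one inserted symbol. Their outputs are concatenations of independent pieces, and only one piece has a different distribution.

For the shorter string this piece comes from one site. It equals a given string of length $k$ with probability $f=\pi(k)q^{-k}$. For the longer string it comes from a site, a symbol and another site. The corresponding probability $g$ satisfies
$$\eta\pi(0)f\le g\le q^{-k}\big((\pi*\pi)(k)+q(\pi*\pi)(k-1)\big)=O(q/\eta)f.$$
The last step uses $\sum_{i=0}^k(i+1)^{-2}(k-i+1)^{-2}=O((k+1)^{-2})$. Also $\pi(0)\ge1/2$. ∎

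### 4.2 Anchors

Given $z$, put $N=\lfloor|z|/(2W)\rfloor$. For $1\le c\le N$, the $c$-th *probe* is the substring $z[(2c-1)W,2cW)$.

For a repeat-free $x$, *anchor $c$* is the leftmost length-$w$ substring of probe $c$ that occurs in $x$. Let $\mathrm{pos}_c(x)$ be its unique starting position in $x$. Put $\mathrm{pos}_0(x)=0$ and $\mathrm{pos}_{N+1}(x)=n$.

Say that $z$ *fits* $x$ if $x$ is repeat-free, all anchors exist, and
$$w\le\mathrm{pos}_{c+1}(x)-\mathrm{pos}_c(x)\le4W\qquad(0\le c\le N).$$
These positions then cut $x$ into pieces $x^{(0)},\dots,x^{(N)}$, and $N<n$.

**Lemma 7.** If $x$ is uniform in $\Sigma^n$ and $z$ is drawn from $P(\cdot\mid x)$, then $z$ fits $x$ with probability $1-o(1)$.

*Proof.* In a stretch of $10W$ symbols of $x$ and their sites, the number $Y$ of deleted and inserted symbols satisfies
$$\mathbb E\,2^Y\le(1+O(\eta))^{20W+1}=O(1).$$
So with probability $1-O(n2^{-w})$, every such stretch has $Y\le w$. Condition on deletion positions and insertion lengths with this property. The symbols of $x$ and the inserted symbols remain independent and uniform.

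For a position $i$ of $z$, let $s(i)$ be the position or site of $x$ that produced it. Then $s(i')-s(i)=i'-i+O(w)$ whenever $0\le i'-i\le4W$. The ends of $z$ correspond to the ends of $x$ up to $O(w)$. Each probe has length $w^3$ and is affected by $O(w)$ edits. It therefore contains an intact length-$w$ substring of $x$, so all anchors exist.

The substring $z[i,i+w)$ is determined by inserted symbols and by symbols of $x$ within $O(w)$ of $s(i)$. It equals any given window of $x$ disjoint from these with probability $q^{-w}$. Take a union bound over $O(n^2)$ pairs. With probability $1-O(1/n)$, every occurrence in $x$ of every $z[i,i+w)$ starts at $s(i)+O(w)$.

Consecutive anchors start between $W$ and $3W$ apart in $z$. The first starts between $W$ and $2W$, and the last starts within $3W$ of the end. This gives the required bounds on the piece lengths. The last piece has length at least $w$ because it contains its anchor. ∎

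### 4.3 Edits become bursts

Colour all strings of length at most $4W$ with colours in $\{1,\dots,Q\}$, so that distinct strings get different colours if their lengths differ or their edit distance is at most $6t$. Greedy colouring, separately for each length, gives $Q=\mathrm{polylog}$. When $z$ fits $x$, let $\chi_z(x)$ be the vector of colours of the pieces of $x$.

Suppose $z$ fits both $x$ and $y$, and fix an alignment of $x$ and $y$ with at most $2t$ edits. An anchor occurrence in either string is *intact* if it is matched to $w$ consecutive equal symbols of the other string. Call $c$ *stable* if anchor $c$ is intact in both strings. The indices $0$ and $N+1$ also count as stable.

If $1\le c\le N$ is stable, each string contains the other's anchor $c$. By the leftmost rule the two anchors are equal, and by repeat-freeness they are matched to each other. So the stable indices cut the alignment into *segments*. Call a segment *active* if it contains an edit.

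**Lemma 8.** Put $b=4t+1$. Each segment comprises at most $b$ pieces. If $x\ne y$, then $\chi_z(y)-\chi_z(x)$ is nonzero and is supported on the pieces of the at most $2t$ active segments.

*Proof.* The anchors of a string are disjoint, so an edit spoils at most one anchor in each string. At most $4t$ indices are therefore unstable, which proves the first claim.

An inactive segment has no interior index, since that index would be stable. It thus consists of one piece, which is the same in $x$ and $y$.

Suppose $\chi_z(x)=\chi_z(y)$. Corresponding pieces then have equal lengths, so they occupy the same intervals in $x$ and $y$. The alignment moves each endpoint of an interval by at most $2t$, so $\mathrm{ED}(x^{(c)},y^{(c)})\le6t$. Equal colours now force equal pieces, and $x=y$. ∎

**Lemma 9.** Let $\mathcal P$ be a set of pairs $(x,z)$, with $z$ fitting $x$, that has probability $1-o(1)$ in the experiment of Lemma 7. Suppose its pairs can be labelled with $H$ labels so that $(x,z)$ and $(y,z)$ get different labels whenever $0<\mathrm{ED}(x,y)\le2t$. Then
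$$r_{\rm edit}(n,t)\le\log H+O(\log\log n).$$
The same holds with $d$ and $r_{\rm del}$ in place of $\mathrm{ED}$ and $r_{\rm edit}$.

*Proof.* Put $K((z,h)\mid x)=P(z\mid x)$ if $(x,z)\in\mathcal P$ has label $h$, and put it equal to 0 otherwise. This has mass at least $1/2$ for a $1-o(1)$ fraction of strings $x$. Apply Lemma 4 to these strings, with all bad parts zero. Then $B=0$, and Lemma 6 gives $A\le H\cdot\mathrm{polylog}$. ∎

## 5. Proof of Theorem 2

A *$k$-burst* is a nonzero integer vector with entries in $[-Q,Q]$ whose support is covered by $k$ intervals of length $b$. Elements $g_i$ of an abelian group *detect* a vector $e$ if $g(e):=\sum e_ig_i\ne0$.

By Lemmas 7–9, it suffices to detect all $2t$-bursts of length $n$ in a group of size $n^{2t-1-\varepsilon_t}\,\mathrm{polylog}$. We then label $(x,z)$ by $g(\chi_z(x))$.

We use two tools.

**Greedy extension** (Varshamov's argument [12]). Let $\Gamma$ be a vector space over $\mathbb F_p$, where the prime $p$ exceeds the absolute values of all entries considered. Let $\mathcal E$ be a family of vectors whose supports all meet an index set $I$. Suppose each $i\in I$ lies in the supports of fewer than $|\Gamma|$ members. Then any choice of the $g_i\in\Gamma$ outside $I$ extends to one that detects all of $\mathcal E$.

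To see this, choose the $g_i$ for $i\in I$ in increasing order. Each member of $\mathcal E$ forbids one value, at the last index of its support in $I$.

**Yekhanin–Dumer codes** [13, Section III]. Let $m>(2t-2)!$ and $p>2t-2$ be primes. There is a linear code over $\mathbb F_p$ of length $p^m$, distance at least $2t+1$, and codimension at most
$$(2t-2)m+\lceil m/(2t-1)\rceil+1.$$
This is at most $(2t-1)m$. So there are $p^m$ vectors $h_a\in\mathbb F_p^{(2t-1)m}$, any $2t$ of which are linearly independent.

**Parameters.** Put $\ell=\lceil n^{\varepsilon_t}\rceil$. Choose a prime $p\in[\kappa\ell^{t-1},2\kappa\ell^{t-1}]$, where $\kappa$ is a sufficiently large power of $\log n$. The polylogarithmic factors in the counts of bursts below do not depend on $\kappa$.

Divide the $n$ indices into *cells* of length $\ell$ separated by gaps of length $b$, truncating at the end. There are at most $p^m$ cells. Let $I$ be the union of the gaps, so that $|I|=O(n/\ell)$.

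**Within a cell.** At most $\ell^{t-1}\mathrm{polylog}$ $t$-bursts contain a given index, even if entries up to $2Q$ are allowed. Greedy extension gives $f_1,\dots,f_\ell\in\mathbb F_p$ detecting all of these. Since $t\ge2$, the map $e\mapsto f(e)$ is injective on the set consisting of the 1-bursts and zero.

Now count the $2t$-bursts $e$ in a cell that contain a given index and satisfy $f(e)=0$. Split $e$ into $2t$ parts, each a 1-burst or zero, with the first containing the given index. The last part is determined by the others. So the count is at most $\ell^{2t-2}\mathrm{polylog}<p^2$. Greedy extension gives $f'_1,\dots,f'_\ell\in\mathbb F_p^2$ detecting all of these bursts.

**Bursts avoiding the gaps.** Put $\Gamma=\mathbb F_p^{(2t-1)m+2}$. To position $u$ of cell $a$, assign $(f_uh_a,f'_u)\in\Gamma$.

Let $e$ be a $2t$-burst that vanishes on $I$. Each of its covering intervals meets at most one cell. If $e$ is supported in one cell, then $f$ or $f'$ detects it. Otherwise its restriction to some cell is a $t$-burst, on which $f$ is nonzero. At most $2t$ cells are involved, so the independence of the $h_a$ shows that $e$ is detected.

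**Bursts meeting the gaps.** Add a separate check. For each residue modulo $b$, it sums the entries whose indices lie in $I$ and have that residue, modulo $Q+1$. This check has polylogarithmically many values. It detects $e$ whenever $\operatorname{supp}(e)\cap I$ is nonempty and lies in one interval of length $b$.

For each remaining burst, at least two covering intervals meet $I$. So at most $(n/\ell)\,n^{2t-2}\,\mathrm{polylog}$ remaining bursts contain a given $i\in I$. The identity
$$(t-1)\big((2t-1)m+2\big)=(2t-1)/\varepsilon_t-1$$
gives
$$\kappa\,n^{2t-1}/\ell\le|\Gamma|\le n^{2t-1-\varepsilon_t}\,\mathrm{polylog}.$$
Greedy extension therefore supplies vectors on $I$ that detect all remaining bursts. This proves Theorem 2. For $t=2$ we have $m=3$ and $\varepsilon_2=1/4$. ∎

## 6. Proof of Theorem 3

We construct a label for Lemma 9 in two parts. The first has $O(n^3)$ values and forces the edits into at most three short intervals. The second has $n^{1+o(1)}$ values and detects changes in three such intervals.

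Throughout, $z$ fits distinct strings $x,y$, and we fix an alignment with at most six insertions and deletions.

### 6.1 Forcing the edits into three intervals

Suppose the active segment $s$ has $I_s$ insertions and $D_s$ deletions. By Lemma 8,
$$\mathrm{pos}_c(y)-\mathrm{pos}_c(x)=\sum_s\Delta^s_c,$$
where $\Delta^s_c$ is 0 up to the left end of $s$ and is $I_s-D_s$ from its right end onward. At the at most 12 interior indices of $s$, we have $|\Delta_c^s|\le E:=52W$.

We smooth out these interior values by averaging. Put $M=100E$ and $G=Mw$. From left to right in $\{0,\dots,N+1\}$, place as many *windows* of $2G+1$ indices as fit, separated by gaps of 14 indices. A segment meets at most one window.

Within a window, use weights $\omega_c$ that sum to 1 and are proportional to $(1+1/M)^{-|c-c_0|}$, where $c_0$ is the centre. Outside the window the weights are zero. Every nonempty interval $J$ of at most 12 indices satisfies
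$$E\,\omega(J)\le\min\{\omega(\text{left of }J),\ \omega(\text{right of }J)\}+n^{-2}.\tag{7}$$
Indeed, suppose $J$ comes within $G-2M$ of the centre. Then the $M$ indices on either side of $J$ each have weight at least $e^{-2}\omega(J)/12$, and $Me^{-2}/12\ge E$. Otherwise $\omega(J)=O(2^{-w})=O(n^{-3})$.

Let $\omega_-$ and $\omega_+$ be the weights to the left and right of the interior of $s$. By (7), the average $\sum_c\omega_c\Delta^s_c$ differs from $(I_s-D_s)\omega_+$ by at most $\min(\omega_-,\omega_+)+n^{-2}$. If $I_s\ne D_s$, the average therefore lies between 0 and $I_s-D_s$, up to $n^{-2}$. If $I_s=D_s$, both are at least 1. In either case,
$$-D_s-n^{-2}\le\sum_c\omega_c\Delta_c^s\le I_s+n^{-2}.\tag{8}$$

For window $k$, define
$$R_k(x)=\Big\lfloor\xi+\sum_c\omega_c\,\mathrm{pos}_c(x)\Big\rfloor.$$
Let $\mathcal P$ consist of the fitting pairs for which all these floor arguments are more than $6n^{-2}$ from an integer. Averaging over $\xi\in[0,1]$ gives a fixed $\xi$ for which $\mathcal P$ has probability $1-o(1)$. Assume from now on that $(x,z),(y,z)\in\mathcal P$.

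Put $\delta_k=R_k(y)-R_k(x)$. Let $\sigma_k$ be the sum of $I_s-D_s$ over the segments wholly to the left of window $k$. By (8),
$$\sigma_k-\sum D_s\le\delta_k\le\sigma_k+\sum I_s,\tag{9}$$
where the sums run over the active segments meeting window $k$.

View insertions as steps $+1$ and deletions as steps $-1$. Among the segments meeting window $k$, take the insertions first if $\delta_k\ge\sigma_k$, and the deletions first otherwise. By (9), we get a walk from 0 to 0, of at most six steps, that visits $\delta_1,\delta_2,\dots$ in order.

Extend the sequence $(R_k)$ by a zero at each end. The vector $(\delta_k-\delta_{k-1})_k$ then has sum zero and $\ell_1$ norm at most 6. Fix a prime $p\in(n,2n]$. The first part of the label is
$$\sum_kk^i\big(R_k(x)-R_{k-1}(x)\big)\bmod p\qquad(i=1,2,3).$$

Suppose this part agrees for $x$ and $y$. The positive and negative parts of $(\delta_k-\delta_{k-1})_k$ define multisets of equal size, at most 3, with equal first three power sums in $\mathbb F_p$. Newton's identities make these multisets equal. Hence every $\delta_k$ is zero.

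By (9), $\sigma_k=0$ at every window that meets no active segment. Cut at all such windows. Every resulting group of active segments has as many insertions as deletions, so it has at least two edits. There are thus at most three groups, each spanning at most $H=O(G)$ indices.

By Lemma 8, the vector $e=\chi_z(y)-\chi_z(x)$ has at most 78 nonzero entries. It is a sum of one, two or three nonzero parts $e^{(i)}$ with disjoint supports, each lying in an interval of length $H$.

### 6.2 Detecting three intervals

We use convexity, as in Behrend's construction [14].

Choose an $H$-periodic sequence of positive integers $\mu_c\le\mathrm{polylog}$ such that $\sum_c\mu_cu_c\ne0$ for every possible part $u$. This is possible because, up to shifts by $H$, only polylogarithmically many vectors have at most 78 nonzero entries, bounded by $Q$, in an interval of length $H$. A random period with entries from a larger polylogarithmic range works by a union bound.

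Put $r=\lceil\sqrt{\log n/\log\log n}\rceil$ and $a=\lceil n^{1/r}\rceil$, so that $n\le a^r=O(n)$. Let $\tau_0,\tau_1,\dots$ be a Hamiltonian path with unit steps in the grid $\{1,\dots,a\}^r$. Include in the label the vector
$$\sum_c\mu_c\,\chi_z(x)_c\,\big(1,\tau_c,\|\tau_c\|^2\big).$$
Reduce each coordinate modulo a number exceeding its largest possible difference between $x$ and $y$. Since $e$ has at most 78 nonzero entries, this needs only $a^{r+2}(\log n)^{O(r)}$ values.

Suppose these values agree as well. The nonzero integers $\alpha_i=\sum_c\mu_ce_c^{(i)}$ then sum to zero, and
$$\sum_c\mu_ce_c\|\tau_c-\tau\|^2=0\qquad\text{for every }\tau\in\mathbb Z^r.\tag{10}$$
So there are two or three parts, and one of the $\alpha_i$, say $\alpha_1$, has sign opposite to all the others.

Pick $c_i\in\operatorname{supp}e^{(i)}$ for each part. Put $\tau=\tau_{c_1}$ and $D=\max_i\|\tau_{c_i}-\tau\|$. Every point of part $i$ is within distance $H$ of $\tau_{c_i}$, so (10) gives
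$$D^2\le\Big|\sum_{i\ne1}\alpha_i\|\tau_{c_i}-\tau\|^2\Big|\le(D+1)\,\mathrm{polylog}.$$
Thus $D\le\mathrm{polylog}$. For a suitable fixed integer $F=\mathrm{polylog}$, the points $\tau_c$ with $e_c\ne0$ are therefore distinct modulo $F$.

Finally, choose an injection $\theta$ from $(\mathbb Z/F\mathbb Z)^r$ into a prime field of size $O(F^r+Q)$ and characteristic greater than $Q$. Include in the label the sums
$$\sum_c\chi_z(x)_c\,\theta(\tau_c\bmod F)^i\qquad(0\le i<78).$$
By the Vandermonde determinant, these cannot all agree for $x$ and $y$.

The complete label therefore distinguishes $x$ from $y$. The number of labels is at most
$$O(n^3)\cdot a^{r+2}(\log n)^{O(r)}=n^4\,2^{O(\sqrt{\log n\log\log n})}.$$
Lemma 9 proves Theorem 3. ∎
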